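\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{org*}{Organization}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\allowdisplaybreaks[1]

\begin{document}
\title[Singularities and general log-concave measures]{Anti-concentration of polynomials: singularities and general log-concave measures}
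\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that under every isotropic log-concave measure, the anti-concentration of a polynomial is controlled by the singularities of its leading form. If the leading form of a polynomial map restricts on some subspace to $g$, then its small-ball probabilities are at most $\eps^{\lct(g)}$ up to logarithms, where $\lct$ is the log-canonical threshold. The constants do not depend on the dimension, the measure, or the remaining coefficients. If $g$ has rational singularities, the density is uniformly bounded. We also obtain Fourier decay with exponents that approach the optimal value $1$ for nonsingular forms in many variables. In particular, the improved small-ball exponents for multi-affine polynomials and polynomials of bounded individual degree require no independence, which answers a question of Glazer and Mikulincer. The main tool is a localization theorem that reduces an isotropic log-concave measure to bounded dimension while preserving a prescribed restriction of the leading form.
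\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a log-concave random vector in $\R^n$ and let $f$ be a real polynomial of degree $d$. The inequality of Carbery and Wright \cite{CW01} (see also \cite{NSV02}) states that
\begin{equation}\label{eq:CW}
\sup_{b\in\R}\P\left(|f(X)-b|\le\eps\right)\le Cd\left(\frac{\eps}{\sqrt{\Var f(X)}}\right)^{1/d}.
\end{equation}
Two features limit its use. The variance depends on the measure, and it can be far smaller than the coefficients of $f$ suggest. Also, $\frac1d$ is the exponent of the most singular polynomial, $x^d$, and most polynomials should do much better.

Glazer and Mikulincer \cite{GM22,GM26} treated the first issue for product measures, for $L^p$ balls, and, in degrees two and three, for measures invariant under signed permutations. Regarding the second, they explain in \cite[\S1.3 and \S1.5]{GM26} that the correct exponent should come from the singularities of $f$. They ask whether the better exponents known for multi-affine polynomials and for polynomials of bounded individual degree survive without independence, and whether other families admit similar improvements.

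In this work we address both issues for all \emph{isotropic} log-concave measures, that is, those with mean zero and identity covariance. We assume neither independence nor symmetry.

\subsection{Leading forms and their restrictions}

Let $f=(f_1,\dots,f_r):\R^n\to\C^r$ be a polynomial map, and fix integers $1\le d_i\le d$ with $\deg f_i\le d_i$. The \emph{leading form} $f^{\tp}$ is the map whose $i$-th component is the homogeneous part of $f_i$ of degree $d_i$.

\begin{defn}
A map $g:\C^k\to\C^r$ is a \emph{restriction} of $f^{\tp}$ if $g=f^{\tp}\circ V$ for some $V\in\C^{n\times k}$ of operator norm at most $1$.
\end{defn}

For example, one may set all but $k$ of the variables equal to zero. We measure the singularities of $g$ through its complex sublevel sets. With $\zeta$ uniform on the unit polydisc $\D^k\subset\C^k$, put
\[
\Lambda_g(\eps):=\P\left(|g(\zeta)|\le\eps\right),\qquad
\lct(g):=\sup\left\{c\ge0:\ \E|g(\zeta)|^{-2c}<\infty\right\}.
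\]
The second quantity is the \emph{log-canonical threshold}. A nonzero form of degree $d$ has $\frac1d\le\lct(g)\le1$. If it is \emph{nonsingular}, meaning that $\nabla g\neq0$ on $\C^k\setminus\{0\}$, then $\lct(g)=\min(1,\frac kd)$. We will use repeatedly that, by homogeneity,
\begin{equation}\label{eq:doubling}
\Lambda_g(\eps)\le\Lambda_g(L\eps)\le L^{2k}\Lambda_g(\eps)\qquad\text{for }L\ge1.
\end{equation}

\subsection{Main results: anti-concentration without independence}

Our main theorem compares an arbitrary isotropic log-concave measure with the polydisc.

\begin{thm}\label{thm:main}
Let $X$ be an isotropic log-concave random vector in $\R^n$, let $f:\R^n\to\C^r$ be a polynomial map of degree at most $d$, and let $g:\C^k\to\C^r$ be a restriction of $f^{\tp}$. Then for every $\eps>0$,
\[
\sup_{b\in\C^r}\P\left(|f(X)-b|\le\eps\right)\le C\sqrt{\Lambda_g(\eps)}\,\log^C\left(\frac{e}{\Lambda_g(\eps)}\right),
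\]
where $C$ depends only on $d,k$ and $r$.
\end{thm}

Nothing is assumed about the lower-order terms of $f$, or about $f^{\tp}$ outside the chosen subspace. In \S\ref{sec:sharp} we show that the bound is attained, up to the logarithm, by every holomorphic form on $\C^k=\R^{2k}$.

\begin{cor}\label{cor:lct}
Let $X$ be isotropic and log-concave in $\R^n$, and let $0<\eps\le1$.
\begin{enumerate}
\item If $g\not\equiv0$ is a restriction of $f^{\tp}$, then, with $C_g$ depending only on $g$ and $d$,
\[
\sup_b\P\left(|f(X)-b|\le\eps\right)\le C_g\,\eps^{\lct(g)}\log^{C_g}(e/\eps).
\]
\item Let $f$ be a polynomial of degree $d$. Suppose that each variable has degree at most $\ell$ in $f^{\tp}$, and that $f^{\tp}$ has a coefficient of modulus at least $1$. Then
\[
\sup_b\P\left(|f(X)-b|\le\eps\right)\le C_d\,\eps^{1/\ell}\log^{C_d}(e/\eps).
\]
\end{enumerate}
\end{cor}

For product measures, Item (2) is due to Kosov \cite{Kos25}, with the same normalization and an explicit power of the logarithm. The multi-affine case $\ell=1$ was studied by Hu and Paouris \cite{HP24} under independence assumptions. Corollary \ref{cor:lct} answers both parts of the small-ball question from \cite{GM26} mentioned above.

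When the singularities are mild enough, the logarithm disappears.

\begin{thm}\label{thm:density}
Let $X$ be isotropic and log-concave in $\R^n$, let $f:\R^n\to\R^r$ be a polynomial map, and let $g:\C^k\to\C^r$ be a restriction of $f^{\tp}$. Suppose that the scheme $\{g=0\}$ is reduced, has codimension $r$, and has rational singularities. Then $f(X)$ has a density bounded by a constant depending only on $g$.
\end{thm}

The hypothesis holds for every nonsingular form of degree $d$ in $k>d$ variables. For instance, suppose that the matrix of a quadratic polynomial has three eigenvalues of modulus at least $1$. Then its density under any isotropic log-concave measure is bounded by a universal constant.

For the Fourier transform, the relevant singularities are those of the gradient.

\begin{thm}\label{thm:fourier}
Let $X$ be isotropic and log-concave in $\R^n$, let $f:\R^n\to\R$ be a polynomial of degree $d\ge2$, and let $g\not\equiv0$ be a restriction of $f^{\tp}$. Put $\beta=\lct(\nabla g)$. Then for $|t|\ge e$,
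\[
\left|\E e^{\mathrm{i}tf(X)}\right|\le C_g\,|t|^{-\frac{\beta}{1+\beta}}\log^{C_g}|t|.
\]
\end{thm}

If $g$ is nonsingular in $k$ variables, then $\beta=\frac{k}{d-1}$ and the exponent is $\frac{k}{k+d-1}$. It equals $\frac1d$ when $k=1$ and tends to $1$ as $k$ grows.

All three theorems rest on a new localization theorem. The classical localization lemma \cite{LS93,FG06} replaces a log-concave measure by a low-dimensional one with the same prescribed integrals. It gives little control over the subspace carrying the new measure, on which $f$ may become very singular. We show that this can be avoided. Below, $\|\cdot\|$ is the Hilbert--Schmidt norm.

\begin{thm}\label{thm:loc}
For all $d,k,s\in\N$ there is $m\in\N$ with the following property. Let $X$ be isotropic and log-concave in $\R^n$, let $\phi:\R^n\to\R^s$ be bounded and continuous, and let $\delta>0$. Let $\cZ\subset\C^{n\times k}$ be the common zero set of at most $s$ polynomials of degree at most $d$, and suppose that $\cZ$ contains a matrix of operator norm at most $1$. Then there exist an isotropic log-concave vector $Y$ in $\R^m$, a point $a\in\R^n$, and matrices $U\in\R^{n\times m}$ and $W\in\C^{m\times k}$, such that
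\[
\left|\E\phi(X)-\E\phi(a+UY)\right|\le\delta,\qquad UW\in\cZ,\qquad\|W\|\le m.
\]
\end{thm}

We apply it to $\cZ=\{V:f^{\tp}\circ V=g\}$. The polynomial $y\mapsto f(a+Uy)$ then has boundedly many variables, and its leading form composed with $W$ is exactly $g$.

\subsection{Discussion and further questions}

The proof of Theorem \ref{thm:loc} uses the recent solution of the Kannan--Lov\'asz--Simonovits conjecture, stated as Theorem \ref{thm:KLS} below. It enters once, in Lemma \ref{lem:first}. The value of $m$ that we obtain is very large, and so are the powers of the logarithms.

Our results do not contain the variance bounds of \cite{GM26}. Those use the $\ell^2$ norm of the coefficients, which is not a valid normalization for general measures; see \S\ref{sec:norm}.

The picture for Fourier decay is less complete than for small balls. In particular, we do not prove the Fourier analogue of Corollary \ref{cor:lct}(2). The limiting exponent $1$ in Theorem \ref{thm:fourier} cannot be improved: on the isotropic Euclidean ball, $n+2-|X|^2$ converges in law to an exponential variable. We do not know whether this exponent is reached.

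\begin{question}
Suppose that $f^{\tp}$ has a nonsingular restriction $g$ in sufficiently many variables, in terms of $d$. Is $|\E e^{\mathrm{i}tf(X)}|\le C_g/|t|$ for every isotropic log-concave $X$?
\end{question}

\subsection{Strategy of the proof of Theorem \ref{thm:main}}

For a product measure one can condition on all but $k$ coordinates. In general this fails, because an isotropic convex body may have only very short chords in a given direction through most of its points (\S\ref{sec:complex}). We therefore let the matrix $V$ move while the measure is localized.

\begin{itemize}[leftmargin=0.5cm]
\item\textbf{Step 1}: We run stochastic localization for a short time, keeping $\E\phi$ fixed. The measure becomes more log-concave than a Gaussian with precision matrix $B$, and $V$ changes only slightly (Lemma \ref{lem:first}).

\item\textbf{Step 2}: We continue so that $B$ grows like $e^t$, and we drive $V$ by a \emph{complex} Brownian motion. Polynomials in $V$ then have no drift. If $A$ is the covariance matrix, the quantity $D=\tr V^*(A^{-1}-B)V$ grows at most like $e^{3t/4}$ (Lemma \ref{lem:second}). The rate $\frac34$ comes from a third-moment inequality (Proposition \ref{prop:third}), and it is essential that it is less than $1$.

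\item\textbf{Step 3}: Classical localization now reduces the dimension. It moves $V$ by about $\sqrt{De^{-t}}$, which is small by Step 2 (Lemma \ref{lem:last}). Hence any one polynomial in $V$ can be kept large (Proposition \ref{prop:norming}).

\item\textbf{Step 4}: We apply this to a polynomial built from the Chow form of $\cZ$, and obtain Theorem \ref{thm:loc}.

\item\textbf{Step 5}: In bounded dimension, a large real sublevel set forces the Bergman kernel of a complex sublevel set to be small. That kernel can only decrease when $f$ is degenerated to $g$, which yields the comparison with $\Lambda_g$ (Proposition \ref{prop:fixed}).
\end{itemize}

\subsection{Further related works}

\subsubsection{General log-concave measures}
Kosov \cite{Kos18,Kos25} strengthened \eqref{eq:CW} to Besov regularity and Fourier decay of order $\frac1d$. Kosov and Zhukova \cite{KZ26} treated maps to $\R^r$ and obtained the small-ball exponent $\frac{r}{r(d-1)+1}$, with constants depending on a covariance matrix of monomials in $f(X)$. These works also reduce to bounded dimension by localization. Their hypotheses are integral conditions, which classical localization preserves, and their exponents are the same for all maps of a given degree. For recent results on multi-affine polynomials on the cube, see \cite{AFY26}.

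\subsubsection{Singularities}
The log-canonical threshold does not increase under restriction or specialization \cite{DK01}, and Theorem \ref{thm:main} is a dimension-free counterpart of this principle. Aizenbud and Avni \cite{AA16} proved that flat maps whose fibers are reduced with rational singularities push smooth $p$-adic measures to measures with continuous density. Theorem \ref{thm:density} is an analogue for log-concave measures. The use of Berndtsson's theorem along a degeneration in Step 5 is in the spirit of \cite{BL16}.

\subsubsection{Stochastic localization and moment maps}
Stochastic localization is due to Eldan \cite{Eld13}; we use the form in \cite{LV16}. The idea of switching off a few directions of the noise in order to preserve constraints appears in Klartag's work \cite{Kla18}. The proof of Proposition \ref{prop:third} combines the moment map \cite{Kla14,Fat19} with the $H^{-1}$ method of \cite{BaK20}, in a metric adapted to the quadratic form. This follows the approach of Letwin \cite{Let26} to the variance of quadratic forms.

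\begin{org*}
Section \ref{sec:loc} proves Theorem \ref{thm:loc}, assuming the third-moment inequality, which is proved in Appendix \ref{app}. Section \ref{sec:prelim} collects the tools we need from semialgebraic and complex geometry. The anti-concentration results are proved in Section \ref{sec:anti}, and Section \ref{sec:roles} gives examples that explain the form of the statements.
\end{org*}

\section{Localization along algebraic varieties}\label{sec:loc}

The pairing $\langle x,y\rangle=\sum x_iy_i$ is bilinear, also for complex vectors. For a real positive semidefinite matrix $M$ and a complex vector or matrix $V$, we write
\[
M[V]:=\tr(V^*MV)=\|M^{1/2}V\|^2 .
\]
Log-concave measures are allowed to live on affine subspaces. Throughout this section $\phi:\R^n\to\R^s$ is a fixed continuous map.

\subsection{Regular measures and their third moments}

\begin{defn}
A probability measure $\nu$ on $\R^n$ is \emph{regular} if $d\nu=e^{-\Psi}1_K\,dx$, where $K$ is a convex body with smooth boundary, $\Psi$ is smooth near $K$, and $\nabla^2\Psi\succ0$ on $K$. For $B\succ0$, a compactly supported probability measure $\nu$ is \emph{$B$-convex} if the measure $e^{B[x]/2}d\nu(x)$ is log-concave.
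\end{defn}

Every isotropic log-concave measure is a weak limit of regular isotropic ones. Indeed, convolve with a narrow Gaussian, multiply by a wide one, restrict to a large ball, and normalize by an affine map.

Let $\nu$ be $B$-convex, with barycenter $a$ and covariance matrix $A$. The Brascamp--Lieb inequality gives
\begin{equation}\label{eq:BL}
ABA\preceq A.
\end{equation}
If $\nu$ is also regular, we set
\[
J:=A^{-1}-B\succeq0,\qquad T(\xi):=\int\langle\xi,x-a\rangle(x-a)(x-a)^T\,d\nu\quad(\xi\in\C^n).
\]
Note that $T(\xi)\xi'=T(\xi')\xi$. We prove the following in Appendix \ref{app}.

\begin{prop}\label{prop:third}
Let $\nu$ be regular and $B$-convex. For every $\xi\in\C^n$ and every real matrix $0\preceq\Gamma\preceq B$,
\[
J\big[T(\xi)\Gamma^{1/2}\big]\le\tfrac32J[A\xi]\qquad\text{and}\qquad B\big[T(\xi)\Gamma^{1/2}\big]\le2J[A\xi].
\]
\end{prop}

We also need the KLS theorem. Proofs were given in recent preprints by Bizeul, Klartag and Lehec \cite[Theorem 1.1]{BKL26}, by Song and Zhang, on whose earlier criterion \cite{BKL26} builds, and by Balasubramanian and Kasiviswanathan \cite[Theorem 1.1]{BK26}.

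\begin{thm}\label{thm:KLS}
There is a universal constant $C_P$ such that $\Var_\mu(w)\le C_P\int|\nabla w|^2d\mu$ for every isotropic log-concave $\mu$ on $\R^n$ and every locally Lipschitz $w\in L^2(\mu)$.
\end{thm}

\subsection{Stochastic localization with constraints}\label{sec:SL}

Let $\nu$ be regular, and let $\mathsf b_t$ be a standard Brownian motion in $\R^n$. Consider the probability measures
\[
d\nu_t=p_t\,d\nu,\qquad p_t(x)\propto\exp\left(\langle y_t,x\rangle-\tfrac12Q_t[x]\right),
\]
where $y_0=0$, $Q_0=0$, and
\begin{equation}\label{eq:SL}
dy_t=\Gamma_t^{1/2}d\mathsf b_t+\Gamma_ta_t\,dt,\qquad dQ_t=\Gamma_t\,dt.
\end{equation}
Here $\Gamma_t\succ0$ is a control, and $a_t,A_t,T_t$ refer to $\nu_t$. Each $\nu_t$ is regular. It\^o's formula gives the standard identities \cite{Eld13,LV16}
\begin{equation}\label{eq:Ito}
dp_t(x)=p_t(x)\langle x-a_t,\Gamma_t^{1/2}d\mathsf b_t\rangle,\qquad
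dA_t=T_t(\Gamma_t^{1/2}d\mathsf b_t)-A_t\Gamma_tA_t\,dt.
\end{equation}
In particular $d\int\phi_i\,d\nu_t=\langle c_i,\Gamma_t^{1/2}d\mathsf b_t\rangle$, where $c_i=\int\phi_i(x)(x-a_t)\,d\nu_t$ for $1\le i\le s$.

Our controls have the form
\[
\Gamma_t=\Big(M_t^{-1}+\frac1\theta\sum_{i=1}^{\sigma}c_ic_i^T\Big)^{-1},\qquad 0<\theta\le1 .
\]
Here $M_t$ is either $I$, or $B+Q_t$ for a fixed $B\succ0$. The list $c_1,\dots,c_\sigma\in\R^n$ consists of the $s$ vectors above and possibly further smooth functions of the state. Since $M_t-\Gamma_t$ is positive semidefinite of rank at most $\sigma$, and $\Gamma_t^{-1}\succeq\theta^{-1}c_ic_i^T$, we have
\begin{equation}\label{eq:control}
0\prec\Gamma_t\preceq M_t,\qquad\tr(M_t^{-1}\Gamma_t)\ge n-\sigma,\qquad\Gamma_t[c_i]\le\theta.
\end{equation}
The coefficients in \eqref{eq:SL} are smooth. On bounded time intervals they are bounded uniformly in $\theta$, because $a_t$ lies in the support of $\nu$ and $M_t\preceq e^tM_0$. So there is no explosion, $\E|y_t|^2$ is bounded uniformly in $\theta$, and
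\begin{equation}\label{eq:error}
\E\Big|\int\phi\,d\nu_t-\int\phi\,d\nu\Big|^2\le s\theta t.
\end{equation}

We will twice use the following \emph{selection argument}. Suppose we have bounds on the expectations of four nonnegative quantities at a fixed time: $|y_t|^2$, the squared error in the constraints, and two others. By Markov's inequality, for some outcome each of the four is at most $5$ times its bound. We choose such an outcome for each $\theta$ and let $\theta\to0$. The chosen states will lie in a bounded subset of a finite-dimensional space, so a subsequence converges. The limit state defines a regular measure, satisfies the constraints exactly, and satisfies the two other bounds with the factor $5$.

\subsection{Three localization steps}

\begin{lem}\label{lem:first}
Let $\mu$ be regular and isotropic, let $V\in\C^{n\times\ell}$ with $\|V\|\le1$, and let $0<t\le1$. There exist $0\prec B\preceq2I$, a regular $B$-convex measure $\nu$, and $V'\in\C^{n\times\ell}$ such that:
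\begin{enumerate}
\item $\int\phi\,d\nu=\int\phi\,d\mu$.
\item $B[v]\ge\frac t2|v|^2$ on a subspace of $\R^n$ of codimension at most $2s$.
\item $\|V'-V\|^2\le5C_P^2t$ and $J[V']\le10(1+C_P)$, where $J$ refers to $(\nu,B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Solve the Neumann problem for the weighted Laplacian of $\mu$, with the entries of $V^Tx$ as data, and take gradients. This gives a smooth map $u$ with values in $\C^{n\times\ell}$ such that
\begin{equation}\label{eq:u}
\int u^T\nabla h\,d\mu=\int h(x)\,V^Tx\,d\mu\qquad\text{for all smooth }h.
\end{equation}
Taking $h$ linear gives $\int u\,d\mu=V$. Taking for $h$ the conjugates of the solutions and using Theorem \ref{thm:KLS} gives $\int\|u\|^2d\mu\le C_P$.

Run the process from $\mu$ with $M_t=I$ and $\sigma=s$, and put $V'=\int u\,d\nu_t$. We have $\nabla p_t=p_t\eta_t$, where $\eta_t(x)=y_t-Q_tx$. For fixed $x$,
\[
d\eta_t(x)=\Gamma_t^{1/2}\big(d\mathsf b_t-\Gamma_t^{1/2}(x-a_t)\,dt\big).
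\]
By Girsanov's theorem, the term in parentheses is a Brownian increment under the probability measure with density $p_t(x)$. As $\Gamma_t\preceq I$,
\begin{equation}\label{eq:Fisher}
\E\big[p_t(x)\,\eta_t(x)\eta_t(x)^T\big]\preceq tI.
\end{equation}

We first bound $V'-V$ by a maximal correlation estimate, as in \cite{KO25}. Let $w$ be real and bounded with $\int w\,d\mu=0$. Set $Z=\int w\,d\nu_t$ and $h(x)=\E[Zp_t(x)]$. By \eqref{eq:Fisher} and Cauchy--Schwarz, $|\nabla h(x)|^2\le t\,\E[Z^2p_t(x)]$. Theorem \ref{thm:KLS} then gives
\[
\E Z^2=\int wh\,d\mu\le\|w\|_{L^2(\mu)}\left(C_Pt\,\E Z^2\right)^{1/2}.
\]
Thus $\E Z^2\le C_Pt\int w^2d\mu$. Applying this to the real and imaginary parts of the entries of $u-V$ yields $\E\|V'-V\|^2\le C_P^2t$.

Next, apply \eqref{eq:u} to the coordinates of $(x-a_t)p_t(x)$. This gives
\[
V'=\int(x-a_t)\big(V^Tx-u^T\eta_t\big)^T\,d\nu_t .
\]
The coordinates of $A_t^{-1/2}(x-a_t)$ are orthonormal in $L^2(\nu_t)$. By Bessel's inequality, $\E p_t(x)=1$ and \eqref{eq:Fisher},
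\[
\E A_t^{-1}[V']\le\E\int|V^Tx-u^T\eta_t|^2\,d\nu_t\le2+2C_Pt.
\]

Finally, \eqref{eq:control} gives $0\preceq Q_t\preceq tI$ and $\tr(tI-Q_t)\le st$. These bounds persist in the limit state $(y,Q,V')$ given by the selection argument, so at most $2s$ eigenvalues of $Q$ are less than $\frac t2$. Choose $0<\eps_0\le1$ such that $\mu$ is $\eps_0I$-convex, and take $B=Q+\eps_0I$. Since $J\preceq A^{-1}$, the lemma follows.
\end{proof}

The next lemma is the main step. It increases $B$ by a larger factor than it increases $J[V]$.

\begin{lem}\label{lem:second}
Let $\nu$ be regular and $B$-convex, let $V\in\C^{n\times\ell}$, and let $R_1,\dots,R_{s'}$ be holomorphic polynomials on $\C^{n\times\ell}$. There exist $B\preceq B'\preceq e^{24}B$, a regular $B'$-convex measure $\nu'$, and $V'\in\C^{n\times\ell}$ such that:
\begin{enumerate}
\item $\int\phi\,d\nu'=\int\phi\,d\nu$, and $R_i(V')=R_i(V)$ for all $i$.
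\item $B'[v]\ge e^{21}B[v]$ on a subspace of $\R^n$ of codimension at most $8(s+2s')$.
\item $J'[V']\le5e^{18}J[V]$ and $B[V'-V]\le7e^{18}J[V]$, where $J'$ refers to $(\nu',B')$.
\end{enumerate}
\end{lem}

\begin{proof}
Run the process with $M_t=B_t:=B+Q_t$. Then $\nu_t$ is $B_t$-convex, and we put $J_t=A_t^{-1}-B_t$. Let $\mathsf z_t=\mathsf b_t+\mathrm{i}\mathsf b_t'$, where $\mathsf b'$ is an independent Brownian motion, and let
\begin{equation}\label{eq:V}
dV_t=\tfrac12\,T_t\big(\Gamma_t^{1/2}d\mathsf z_t\big)A_t^{-1}V_t,\qquad V_0=V.
\end{equation}
The brackets between the coordinates of $\mathsf z$ all vanish, so holomorphic functions of $V_t$ have no It\^o correction. Thus $dR_i(V_t)=\langle c_i',\Gamma_t^{1/2}d\mathsf z_t\rangle$, where $c_i'\in\C^n$ is a smooth function of $(y_t,Q_t,V_t)$ that does not involve $\Gamma_t$. We add the real and imaginary parts of the $c_i'$ to the list defining $\Gamma_t$, so that $\sigma=s+2s'$. By \eqref{eq:control},
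\begin{equation}\label{eq:Rerror}
\E|R_i(V_t)-R_i(V)|^2\le4\theta t.
\end{equation}
The coefficients in \eqref{eq:V} grow at most linearly in $V_t$ while $(y_t,Q_t)$ stays bounded. Hence the enlarged system does not explode either.

We compute the drift of $D_t:=J_t[V_t]$. Drop the index $t$, and put $T_j=T(\Gamma^{1/2}e_j)$ and $\Xi=A^{-1}V$. By \eqref{eq:Ito},
\[
d(A^{-1})=-\sum_jA^{-1}T_jA^{-1}d\mathsf b^j+\Gamma\,dt+\sum_jA^{-1}T_jA^{-1}T_jA^{-1}dt,
\]
and the term $\Gamma\,dt$ cancels in $dJ$. The drift of $\tr(V^*JV)$ has three parts:
\begin{itemize}
\item the drift of $J$ contributes $\sum_jA^{-1}[T_j\Xi]$;
\item the brackets of $J$ with $V$ and with $V^*$ contribute $-\frac12\sum_jA^{-1}[T_j\Xi]$ each;
\item the bracket of $V^*$ with $V$ contributes $\frac14\cdot2\sum_jJ[T_j\Xi]$.
\end{itemize}
The first two parts cancel. Let $\xi$ range over the columns of $\Xi$. Since $T_j\xi=T(\xi)\Gamma^{1/2}e_j$, Proposition \ref{prop:third} shows that the drift equals
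\[
\tfrac12\sum_\xi J\big[T(\xi)\Gamma^{1/2}\big]\le\tfrac34\sum_\xi J[A\xi]=\tfrac34D.
\]
So $e^{-3t/4}D_t$ is a nonnegative local supermartingale, and $\E D_t\le e^{3t/4}D_0$. In particular $\E D_{24}\le e^{18}D_0$. Since $B\preceq B_t$, the second inequality of Proposition \ref{prop:third} gives
\[
\E B[V_{24}-V]\le\E\int_0^{24}\tfrac12\sum_\xi B_t\big[T_t(\xi)\Gamma_t^{1/2}\big]dt\le\int_0^{24}\E D_t\,dt\le\tfrac43e^{18}D_0 .
\]
Apply the selection argument at time $24$, with the sum of the errors in \eqref{eq:error} and \eqref{eq:Rerror} as the error in the constraints. This gives $(\nu',B',V')$ satisfying Items (1) and (3).

By \eqref{eq:control}, $B_t\preceq e^tB$ and $\frac{d}{dt}\log\det B_t\ge n-\sigma$. Hence the eigenvalues of $B^{-1/2}B'B^{-1/2}$ are $e^{24-\gamma_i}$, with $\gamma_i\ge0$ and $\sum\gamma_i\le24\sigma$. At most $8\sigma$ of the $\gamma_i$ exceed $3$, which proves Item (2).
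\end{proof}

\begin{lem}\label{lem:last}
Let $\nu$ be regular and $B$-convex, and let $V\in\C^{n\times\ell}$. Suppose that $B[v]\ge\beta|v|^2$ on a subspace $E\subset\R^n$ of codimension $c$, where $\beta>0$. Then there exist $m=O_{s,\ell,c}(1)$, an isotropic log-concave $Y$ in $\R^m$, and $a\in\R^n$, $U\in\R^{n\times m}$, $W\in\C^{m\times\ell}$, such that
\[
\E\phi(a+UY)=\int\phi\,d\nu,\qquad\|UW-V\|^2\le\frac{J[V]}{\beta},\qquad\|W\|^2=J[V]+B[V].
\]
\end{lem}

\begin{proof}
Let $\Xi=A^{-1}V$. Let $F\subset\R^n$ be spanned by $E^\perp$ and by the real and imaginary parts of the columns of $\Xi$ and $BV$. Consider the $B$-convex probability measures on the support of $\nu$ that have the same integral of $\phi$ as $\nu$, and whose marginal on $F$ has the same first and second moments. These conditions can be written as $\int\psi\,d\nu'=0$, for a continuous map $\psi:\R^n\to\R^m$ with $m=O_{s,\ell,c}(1)$. The set of such measures is nonempty, and it is weakly compact because log-concavity is preserved under weak limits \cite{Bor74}. Let $\nu'$ minimize the trace of the covariance matrix in this set, and let $a$ be its barycenter.

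We claim that $\nu'$ lives on an affine subspace of dimension at most $m$. This is the usual bisection argument \cite{LS93,FG06}. Consider the map
\[
v\longmapsto\int_{\{\langle v,x-a\rangle>0\}}\psi\,d\nu'
\]
on unit vectors parallel to the affine hull of the support of $\nu'$. It is continuous and odd. If the claim fails, it has a zero by the Borsuk--Ulam theorem. The two corresponding halves of $\nu'$, once normalized, belong to our set. They have different barycenters, so one of them has a covariance matrix of smaller trace. This is a contradiction.

Thus $\nu'$ is the law of $a+UY$ with $Y$ isotropic and log-concave in $\R^m$; if needed, we add independent coordinates to $Y$ and zero columns to $U$. Its covariance matrix $A'=UU^T$ agrees with $A$ as a bilinear form on $F$. Put $W=U^T\Xi$. Then
\[
\|W\|^2=A'[\Xi]=A[\Xi]=J[V]+B[V].
\]
The columns of $UW-V=(A'-A)\Xi$ are orthogonal to $F$. So they lie in $E\otimes\C$, and they are $B$-orthogonal to the columns of $V$. Using \eqref{eq:BL} for $\nu'$, we conclude that
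\[
\beta\|UW-V\|^2\le B[UW-V]=B[A'\Xi]-B[V]\le A'[\Xi]-B[V]=J[V].\qedhere
\]
\end{proof}

\subsection{Keeping one polynomial large}

For a polynomial $R$ of degree at most $q$ on a complex Euclidean space, let $\|R\|_\infty$ be the maximum of $|R|$ on the unit ball. Restricting to complex lines, the maximum principle and Cauchy's estimate give, for $L\ge1$,
\begin{equation}\label{eq:growth}
|R|\le L^q\|R\|_\infty\quad\text{and}\quad|\nabla R|\le(L+1)^q\|R\|_\infty\quad\text{on the ball of radius }L.
\end{equation}

\begin{prop}\label{prop:norming}
Let $\mu$ be regular and isotropic, and let $R$ be a polynomial of degree at most $q$ on $\C^{n\times\ell}$. There exist $m=O_{q,s,\ell}(1)$, an isotropic log-concave $Y$ in $\R^m$, and $a\in\R^n$, $U\in\R^{n\times m}$, $W\in\C^{m\times\ell}$, such that
\[
\E\phi(a+UY)=\int\phi\,d\mu,\qquad|R(UW)|\ge\tfrac12\|R\|_\infty,\qquad\|W\|+\|UW\|=O_{q,s,\ell}(1).
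\]
\end{prop}

\begin{proof}
All constants below depend only on $q,s,\ell$. Assume that $\|R\|_\infty=1$, and choose $V$ in the unit ball with $|R(V)|=1$. Apply Lemma \ref{lem:first} with a constant $t$ so small that $(5C_P^2t)^{1/2}\le\frac143^{-q}$. We obtain $(\nu_0,B_0,V_0)$ and a subspace $E_0$. By \eqref{eq:growth}, $|R(V_0)|\ge\frac34$.

Put $\beta_j=\frac t2e^{21j}$. We construct $(\nu_j,B_j,V_j,E_j)$ inductively, so that $B_j[v]\ge\beta_j|v|^2$ on $E_j$ and the codimension of $E_j$ is bounded in terms of $j,s,\ell$. Given stage $j$, apply Lemma \ref{lem:second} to the polynomial $R$ together with the coordinates, in a basis of $E_j^\perp$, of the projections of the columns to $E_j^\perp$. Let $E_{j+1}$ be the intersection of $E_j$ with the subspace from Item (2) of that lemma.

The integral of $\phi$ and the value $R(V_j)$ do not depend on $j$. Since $5e^{18}\le\frac14e^{21}$,
\[
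\frac{J_j[V_j]}{\beta_j}\le4^{-j}\frac{J_0[V_0]}{\beta_0}\le C4^{-j}.
\]
The columns of $V_{j+1}-V_j$ lie in $E_j\otimes\C$, and therefore
\[
\|V_{j+1}-V_j\|^2\le\frac{B_j[V_{j+1}-V_j]}{\beta_j}\le7e^{18}C4^{-j}.
\]
Hence $\|V_j\|\le L$ for a constant $L\geq1$ that does not depend on $j$.

Now fix the least $j$ with $(C4^{-j})^{1/2}\le\frac14(L+2)^{-q}$, and apply Lemma \ref{lem:last} at stage $j$. Then $\|UW-V_j\|\le\frac14(L+2)^{-q}$, so $|R(UW)|\ge\frac12$ by \eqref{eq:growth}. Finally, $\|W\|^2=J_j[V_j]+B_j[V_j]$ is bounded, because $B_j\preceq2e^{24j}I$.
\end{proof}

\subsection{Proof of the localization theorem}

The next lemma turns the inequality in Proposition \ref{prop:norming} into exact membership in a variety.

\begin{lem}\label{lem:chow}
Let $\cZ\subset\C^N$ be the common zero set of at most $s$ polynomials of degree at most $d$, and suppose it contains a point $z_*$ with $|z_*|\le1$. There exist $0\le c\le s$ and a nonzero polynomial $R$ on $(\C^N)^{c+1}$, of degree $O_{d,s}(1)$, with the following property. If $z=(z_0,\dots,z_c)$ satisfies $|z|\le L$ and $|R(z)|\ge\frac12\|R\|_\infty$, then $z_0+\sum_{i=1}^ct_iz_i\in\cZ$ for some complex numbers $t_i=O_{d,s,L}(1)$.
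\end{lem}

\begin{proof}
If $\cZ=\C^N$, take $c=0$ and $R=1$. Otherwise, replace $\cZ$ by an irreducible component through $z_*$. It has codimension $1\le c\le s$ and, by B\'ezout's inequality, degree $p\le d^s$. Let $\widehat\cZ\subset\C\times\C^N$ be the closure of the cone over $\{1\}\times\cZ$. Its \emph{Chow form} \cite[Chapter 3, \S2]{GKZ94} is a form $\mathrm{Ch}$ of degree $p$ in the Pl\"ucker coordinates such that $\mathrm{Ch}(x_1\wedge\dots\wedge x_c)=0$ if and only if a nontrivial linear combination of $x_1,\dots,x_c\in\C^{N+1}$ lies in $\widehat\cZ$. We normalize it so that
\[
\max_{|x_1|,\dots,|x_c|\le1}|\mathrm{Ch}(x_1\wedge\dots\wedge x_c)|=1.
\]

Given $z$, put $\hat z_0=(1,z_0)$ and $\hat z_i=(0,z_i)$ for $i\ge1$. Define a form of degree $p$ in $u\in\C^{c+1}$ and a cone by
\[
\Phi_z(u)=\mathrm{Ch}\Big(\sum_{i=0}^c(-1)^iu_i\bigwedge_{j\ne i}\hat z_j\Big),\qquad
\mathcal T_z=\Big\{t\in\C^{c+1}\setminus\{0\}:\ \sum_it_i\hat z_i\in\widehat\cZ\Big\}.
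\]
For $|u|=1$, the argument of $\mathrm{Ch}$ is the wedge product of the images, under $t\mapsto\sum t_i\hat z_i$, of an orthonormal basis of the hyperplane $\langle u,t\rangle=0$. Hence $|\Phi_z(u)|\le(1+|z|)^{cp}$, and $\Phi_z(u)=0$ exactly when this hyperplane meets $\mathcal T_z$. If $\Phi_z\not\equiv0$, then the projective variety $\P\mathcal T_z$ misses a hyperplane, so it is finite. By the Nullstellensatz, in that case
\begin{equation}\label{eq:factor}
\Phi_z(u)=\gamma\prod_{j=1}^p\langle u,t^j\rangle\qquad\text{with }t^j\in\mathcal T_z,\ |t^j|=1.
\end{equation}

We now choose $R$. Let $x_i=(b_i,x_i')$ attain the maximum in the normalization. Take $z_0=z_*$ and $z_i=x_i'-b_iz_*$, so that $|z_i|\le2$ and $x_i=\hat z_i+b_i\hat z_0$. For this $z$ we have $|\Phi_z(1,-b_1,\dots,-b_c)|=1$. Also $(1,0,\dots,0)\in\mathcal T_z$, so $u_0$ divides $\Phi_z$. Therefore some monomial divisible by $u_0$ has a coefficient of modulus $\Omega_{d,s}(1)$ in $\Phi_z$. For general $z$, let $R(z)$ be the coefficient of that monomial. It has degree at most $cp$, and $\|R\|_\infty=\Omega_{d,s}(1)$ by \eqref{eq:growth}.

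Suppose that $|z|\le L$ and $|R(z)|\ge\frac12\|R\|_\infty$. Then \eqref{eq:factor} holds. There is a unit vector $u$ with $|\langle u,t^j\rangle|=\Omega_{d,s}(1)$ for all $j$, so $\gamma=O_{d,s,L}(1)$. Our monomial is divisible by $u_0$, so expanding \eqref{eq:factor} gives $|R(z)|\le O_{d,s}(1)\,|\gamma|\max_j|t_0^j|$. Hence $|t_0^j|=\Omega_{d,s,L}(1)$ for some $j$, and we take $t=t^j/t^j_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Choose a regular isotropic $\mu$ with $|\int\phi\,d\mu-\E\phi(X)|\le\delta$. The variety $k^{-1/2}\cZ$ meets the unit ball of $\C^{n\times k}$. Let $R$ be the polynomial associated with it by Lemma \ref{lem:chow}, and apply Proposition \ref{prop:norming} with $\ell=k(c+1)$. We obtain $Y,a,U$ and bounded matrices $W_0,\dots,W_c$ with $k$ columns each, such that $z=(UW_0,\dots,UW_c)$ satisfies the hypothesis of Lemma \ref{lem:chow}. Then $W=\sqrt k\,(W_0+\sum t_iW_i)$ is bounded and $UW\in\cZ$. Adding dummy coordinates, we may enlarge $m$ so that it depends only on $d,k,s$ and $\|W\|\le m$.
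\end{proof}

\section{Preliminaries in semialgebraic and complex geometry}\label{sec:prelim}

We use the following sharp form of the Yomdin--Gromov lemma, due to Binyamini and Novikov.

\begin{thm}[{\cite[Theorem 1]{BN19}}]\label{thm:BN}
Let $S\subset[0,1]^N$ be a semialgebraic set of dimension $m$, and let $q\in\N$. Then $S$ is covered by the images of at most $Cq^m$ maps $\chi:(0,1)^m\to S$ of class $C^q$, whose coordinates satisfy $|\partial^\alpha\chi_i|\le\alpha!$ for $|\alpha|\le q$. The constant $C$ depends only on $N$ and on the number and degrees of the polynomials defining $S$.
\end{thm}

For a bounded open set $\Omega\subset\C^N$ and $z\in\Omega$, the Bergman kernel $K_\Omega(z)$ is the supremum of $|w(z)|^2$ over holomorphic $w$ with $\int_\Omega|w|^2\le1$. Taking $w$ constant gives $K_\Omega\ge1/\Vol(\Omega)$.

\begin{thm}[{Berndtsson \cite[Theorem 1.1]{Ber06}}]\label{thm:Ber}
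Let $\Omega\subset\C\times\C^N$ be a bounded pseudoconvex open set, with slices $\Omega_\lambda\subset\C^N$. Then $(\lambda,z)\mapsto\log K_{\Omega_\lambda}(z)$ is plurisubharmonic on $\Omega$.
\end{thm}

We also record three standard estimates for complex sublevel sets. Write $\Delta g$ for the vector of $r\times r$ minors of the Jacobian matrix of $g:\C^k\to\C^r$.

\begin{lem}\label{lem:volumes}
Let $g\not\equiv0$ have homogeneous components of positive degrees, and let $0<\eps,\lambda\le1$.
\begin{enumerate}
\item $\Lambda_g(\eps)\le C_g\,\eps^{2\lct(g)}\log^k(e/\eps)$.
\item If $g$ is as in Theorem \ref{thm:density}, there is $\sigma>0$, depending only on $g$, such that
\[
\P\left(|g(\zeta)|\le\eps,\ |\Delta g(\zeta)|\le\lambda\right)\le C_g\,\eps^{2r}\lambda^{2\sigma}\log^k\big(e/(\eps\lambda)\big).
\]
\item If $r=1$, each variable has degree at most $\ell$ in $g$, and some coefficient of $g$ has modulus at least $1$, then $\Lambda_g(\eps)\le C_{k,\ell}\,\eps^{2/\ell}\log^k(e/\eps)$.
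\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $G\ge0$ satisfies
\begin{equation}\label{eq:neg}
\E\,G(\zeta)^{-2c}\le C(1-c)^{-k}\qquad\text{for }0\le c<1.
\end{equation}
Markov's inequality with $1-c=1/\log(e/t)$ gives $\P(G\le t)\le C't^2\log^k(e/t)$ for $t\le1$. So it is enough to prove \eqref{eq:neg} for $G=|g|^{\lct(g)}$, for $G=|g|^r|\Delta g|^\sigma$, and for $G=|g|^{1/\ell}$, respectively.

For the first two, take a log resolution of the ideal generated by $g$, and in Item (2) also of the ideal generated by $\Delta g$. In local coordinates $w$, the functions $|g|$, $|\Delta g|$ and the modulus of the complex Jacobian are comparable to $\prod|w_j|^{a_j}$, $\prod|w_j|^{a_j'}$ and $\prod|w_j|^{\kappa_j}$. Hence \eqref{eq:neg} holds for $G=|g|^\alpha|\Delta g|^\sigma$ as soon as
\[
\alpha a_j+\sigma a_j'\le\kappa_j+1
\]
for each of the finitely many divisors involved. With $\alpha=\lct(g)$ and $\sigma=0$ this follows from the definition of $\lct(g)$.

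In Item (2), inversion of adjunction for complete intersections (\cite[Theorem 2.1]{Mus01}, \cite{EM04}) says that $ra_j\le\kappa_j+1$ for every divisor, with strict inequality unless the divisor dominates $\{g=0\}$. In that exceptional case $a_j'=0$, since $\{g=0\}$ is generically smooth. So any sufficiently small $\sigma>0$ works.

For Item (3), a nonzero polynomial of degree at most $\ell$ in one variable can be written as $\gamma\prod_i\frac{\zeta-w_i}{\max(1,|w_i|)}$, where $2^\ell|\gamma|$ is at least the modulus of each coefficient. By H\"older's inequality, the mean over $\D$ of its modulus to the power $-2c/\ell$ is at most $C_\ell(1-c)^{-1}|\gamma|^{-2c/\ell}$. Apply this to one variable at a time, always following the monomial whose coefficient has modulus at least $1$.
\end{proof}

\section{Anti-concentration for isotropic log-concave measures}\label{sec:anti}

\subsection{Sublevel sets in bounded dimension}

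Fix the degrees $d_1,\dots,d_r\le d$, the map $g:\C^k\to\C^r$, and $m\in\N$. Let $\mathcal G_m(g)$ be the set of polynomial maps $h:\R^m\to\C^r$ with $\deg h_i\le d_i$ such that
\[
h^{\tp}\circ W=g\quad\text{for some }W\in\C^{m\times k}\text{ with }\|W\|\le m.
\]
This set is semialgebraic, and it is invariant under translations of the source and of the target. Its elements may have arbitrarily large coefficients.

\begin{prop}\label{prop:fixed}
There is $C=C(d,k,r,m)$ such that for every $h\in\mathcal G_m(g)$ and $\eps>0$,
\[
\Vol\{x\in[0,1]^m:|h(x)|\le\eps\}\le C\sqrt{\Lambda_g(\eps)}\,\log^C\big(e/\Lambda_g(\eps)\big).
\]
\end{prop}

\begin{proof}
Dividing $h$ and $g$ by $\eps$, we may assume that $\eps=1$. Let $S$ be the sublevel set, suppose that $v=\Vol(S)>0$, and put $q=\lceil d\log_2(2/v)\rceil$. By the Remez inequality \cite{BG73}, the coefficients of $h$ are at most $Cv^{-d}$ in modulus.

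We first construct a polynomial map $\psi:\C^m\to\C^m$ of degree at most $q$ such that
\begin{equation}\label{eq:chart}
|\det D\psi(0)|\ge\frac{v}{Cq^m},\qquad|\psi|\le C\ \text{ and }\ |h\circ\psi|\le C\ \text{ on }\tfrac14\D^m.
\end{equation}
Apply Theorem \ref{thm:BN}, after rescaling, to the graph of $h$ over $S$. It is covered by $Cq^m$ charts $(\chi,h\circ\chi)$. The images of the maps $\chi$ cover $S$, so one of them has Jacobian at least $v/(Cq^m)$ in modulus at some point, which we take as the origin. Let $\psi$ and $\omega$ be the Taylor polynomials of order $q$ of $\chi$ and $h\circ\chi$ at that point. Their coefficients are bounded by $C$, so $\psi$ and $\omega$ are bounded by $C$ on $\frac12\D^m$. The polynomial map $h\circ\psi-\omega$ is then bounded by $Cv^{-d}$ on $\frac12\D^m$, and it vanishes to order at least $q$ at $0$. By the Schwarz lemma it is at most $Cv^{-d}2^{-q}\le C$ on $\frac14\D^m$. This proves \eqref{eq:chart}.

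Next we degenerate $h$ to $g$. For $(\lambda,z,\xi)\in\C\times\C^m\times\C^k$, let
\[
h_i^\lambda(z,\xi):=\lambda^{d_i}h_i\big(\psi(0)+z+\lambda^{-1}W\xi\big).
\]
This is a polynomial in all the variables, and $h^0(z,\xi)=g(\xi)$. For a sufficiently large constant $L$, the pseudoconvex set
\[
\Omega=\big\{(\lambda,z,\xi):\ |\lambda|<2,\ |z|<L,\ \xi\in\D^k,\ |h^\lambda(z,\xi)|<L\big\}
\]
contains $(\lambda,0,0)$ for all $|\lambda|<2$. It is invariant under $(\lambda,z,\xi)\mapsto(e^{\mathrm{i}\vartheta}\lambda,z,e^{\mathrm{i}\vartheta}\xi)$. So $\lambda\mapsto\log K_{\Omega_\lambda}(0)$ is radial, and it is subharmonic by Theorem \ref{thm:Ber}. Together with \eqref{eq:doubling}, this gives
\begin{equation}\label{eq:Klower}
K_{\Omega_1}(0)\ge K_{\Omega_0}(0)\ge\frac1{\Vol(\Omega_0)}\ge\frac1{C\Lambda_g(1)}.
\end{equation}

For an upper bound, consider $\Theta(x,\xi)=(\psi(x)-\psi(0)-W\xi,\ \xi)$. If $L$ is large enough, \eqref{eq:chart} shows that $\Theta$ maps $P=\frac14\D^m\times\D^k$ into $\Omega_1$. It fixes $0$ and its Jacobian is $\det D\psi$. By B\'ezout's theorem, each point has at most $q^m$ preimages at which the Jacobian is nonzero. For holomorphic $w$ on $\Omega_1$, the mean value inequality and a change of variables give
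\[
|w(0)|^2|\det D\psi(0)|^2\le C\int_P|w\circ\Theta|^2|\det D\Theta|^2\le Cq^m\int_{\Omega_1}|w|^2 .
\]
Thus $K_{\Omega_1}(0)\le Cq^{3m}v^{-2}$. Comparing with \eqref{eq:Klower}, we get
\[
v^2\le C\Lambda_g(1)\log^{3m}(e/v).
\]
If $v\le\Lambda_g(1)$ there is nothing to prove. Otherwise $\log(e/v)\le\log(e/\Lambda_g(1))$, and the proposition follows.
\end{proof}

The density $\rho$ of an isotropic log-concave vector $Y$ in $\R^m$ satisfies
\begin{equation}\label{eq:rho}
\rho(y)\le C_me^{-c_m|y|};
\end{equation}
see, e.g., \cite[\S2]{Kos25}. Summing over unit cubes, we see that the bound of Proposition \ref{prop:fixed} also holds for $\P(|h(Y)-b|\le\eps)$, for every $b\in\C^r$.

\subsection{Small-ball estimates}

Let $g$ be a restriction of $f^{\tp}$. The variety $\{V\in\C^{n\times k}:f^{\tp}\circ V=g\}$ is cut out by at most $r\binom{k+d}{d}$ equations of degree at most $d$, one for each coefficient. Applying Theorem \ref{thm:loc} and setting $h(y)=f(a+Uy)$, we obtain the following.

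\begin{cor}\label{cor:reduce}
There is $m=m(d,k,r)>r$ with the following property. Let $X,f,g$ be as in Theorem \ref{thm:main}, let $\chi:\C^r\to\C$ be bounded and continuous, and let $\delta>0$. Then there exist an isotropic log-concave $Y$ in $\R^m$ and $h\in\mathcal G_m(g)$ such that
\[
|\E\chi(f(X))-\E\chi(h(Y))|\le\delta.
\]
If $f$ is real, then so is $h$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a continuous $\chi$ that lies between the indicator functions of the balls of radii $\eps$ and $2\eps$ around $b$. By Corollary \ref{cor:reduce},
\[
\P(|f(X)-b|\le\eps)\le\delta+\P(|h(Y)-b|\le2\eps).
\]
Bound the last term by Proposition \ref{prop:fixed}, \eqref{eq:rho} and \eqref{eq:doubling}, and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lct}]
The function $t\mapsto\sqrt t\log^C(e/t)$ is increasing on $(0,1]$ up to a constant factor. Item (1) therefore follows from Theorem \ref{thm:main} and Lemma \ref{lem:volumes}(1). For Item (2), restrict $f^{\tp}$ to the at most $d$ variables of a monomial whose coefficient has modulus at least $1$, and use Lemma \ref{lem:volumes}(3).
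\end{proof}

\subsection{Bounded densities}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Constants in this proof depend only on $g$. Let $\mathcal G$ be the set of real maps in $\mathcal G_m(g)$. By Corollary \ref{cor:reduce} and \eqref{eq:rho}, it is enough to show that every $h\in\mathcal G$ pushes Lebesgue measure on $[0,1]^m$ to a measure with density at most $C$.

For $I\subset\{1,\dots,m\}$ with $|I|=r$, let $\Delta_Ih$ be the corresponding minor of $Dh$, and let $\pi_I:\R^m\to\R^{m-r}$ forget the coordinates in $I$. For $\lambda>0$, set
\[
S_{I,\lambda}(h)=\Big\{x\in[0,1]^m:\ h(x)=0,\ \ \lambda<|\Delta_Ih(x)|=\max_{I'}|\Delta_{I'}h(x)|\le2\lambda\Big\},
\]
and let $P_{I,\lambda}(h)=\pi_I(S_{I,\lambda}(h))$. Let $\widetilde\Delta$ be the vector of $r\times r$ minors of $Dh\cdot W$. Its entries have degree at most $d'=\sum(d_i-1)$, and their homogeneous parts of degree $d'$, composed with $W$, give $\Delta g\not\equiv0$. By the Cauchy--Binet formula, $|\widetilde\Delta|\le C\max_I|\Delta_Ih|$. In particular, the critical set of $h$ is null.

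Change variables by $x\mapsto(h(x),\pi_Ix)$ and use B\'ezout's theorem. This shows that the density at almost every $b$ is at most
\[
\sum_I\sum_{\lambda\in2^{\mathbb Z}}\frac{d^r}{\lambda}\Vol P_{I,\lambda}(h-b).
\]
Each volume is at most $1$, and $h-b\in\mathcal G$. So it is enough to prove that for all sufficiently small $\lambda$ and all $h\in\mathcal G$,
\begin{equation}\label{eq:goal}
\Vol P_{I,\lambda}(h)\le C\lambda^{1+\sigma}\log^C(1/\lambda)+C\lambda^2,
\end{equation}
with $\sigma$ from Lemma \ref{lem:volumes}(2). If $d'=0$, then $\widetilde\Delta=\Delta g$ is a nonzero constant and these sets are empty for small $\lambda$. So assume that $d'\ge1$.

Suppose first that the coefficients of $h$ are bounded by $M\ge2$. Put $\eps=c\lambda^2M^{-2r}$ with $c$ small. For $x\in S_{I,\lambda}(h)$, the vectors $w\in\R^I$ with $|Dh(x)w|\le\eps$ form an ellipsoid of volume at least $\eps^r/(C\lambda)$. They satisfy $|w|\le CM^{r-1}\eps/\lambda\le1$. By Taylor's formula and the choice of $\eps$,
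\[
|h(x+w)|\le\eps+CM|w|^2\le2\eps,\qquad\max_{I'}|\Delta_{I'}h(x+w)|\le2\lambda+CM^r|w|\le3\lambda.
\]
By Fubini's theorem,
\[
\frac{\eps^r}{C\lambda}\Vol P_{I,\lambda}(h)\le\Vol\big\{x\in[-1,2]^m:\ |h|\le2\eps,\ |\widetilde\Delta|\le C\lambda\big\}.
\]
Apply Proposition \ref{prop:fixed} to the map $(h/\eps,\widetilde\Delta/\lambda)$, which belongs to $\mathcal G_m(g/\eps,\Delta g/\lambda)$. By \eqref{eq:doubling} and Lemma \ref{lem:volumes}(2), the right-hand side is at most $C\eps^r\lambda^\sigma\log^C(M/\lambda)$. Hence
\begin{equation}\label{eq:M}
\Vol P_{I,\lambda}(h)\le C\lambda^{1+\sigma}\log^C(M/\lambda).
\end{equation}

It remains to remove the dependence on $M$. Let $M(\lambda)$ be the infimum of all $M\ge2$ with the following property: for every $h\in\mathcal G$ there is $h'\in\mathcal G$, with coefficients bounded by $M$, such that
\begin{equation}\label{eq:cover}
P_{I,\lambda}(h)\subset P_{I,\lambda}(h')+[-\lambda^2,\lambda^2]^{m-r}.
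\end{equation}
This infimum is finite. Indeed, fix a grid of mesh $\lambda^2$. There are finitely many possibilities for the collection of cells met by $P_{I,\lambda}(h)$, and we may choose one $h'$ for each. By the Tarski--Seidenberg theorem, $M(\lambda)$ is a semialgebraic function of $\lambda$. So $M(\lambda)<\lambda^{-C}$ for small $\lambda$.

A semialgebraic set of bounded complexity meets each line in boundedly many intervals. Adding the cube in \eqref{eq:cover} one segment at a time therefore increases the volume by at most $C\lambda^2$. Now \eqref{eq:goal} follows from \eqref{eq:M} applied to $h'$.
\end{proof}

\subsection{Fourier decay}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
By Corollary \ref{cor:reduce}, it is enough to bound $\int e^{\mathrm{i}th}\rho$, where $h\in\mathcal G_m(g)$ is real and $\rho$ is an isotropic log-concave density on $\R^m$. Let $0<\lambda\le1$. The map $W^T\nabla h$ belongs to $\mathcal G_m(\nabla g)$. So Proposition \ref{prop:fixed}, \eqref{eq:rho}, \eqref{eq:doubling} and Lemma \ref{lem:volumes}(1) give
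\[
\int_{\{\max_i|\partial_ih|\le\lambda\}}\rho\le C\lambda^\beta\log^C(e/\lambda).
\]
The rest of $\R^m$ is the disjoint union of the sets $\{|\partial_ih|>\lambda,\ |\partial_jh|\le\lambda\text{ for }j<i\}$. The $i$-th set meets each line parallel to $e_i$ in boundedly many intervals on which both $\partial_ih$ and $\rho$ are monotone. By van der Corput's lemma, the integral over each interval is at most $C/(\lambda|t|)$ times the supremum of $\rho$ on the line. By \eqref{eq:rho}, these sets contribute at most $C/(\lambda|t|)$ in total. Take $\lambda=|t|^{-1/(1+\beta)}$.
\end{proof}

\section{On the roles of the exponent, the normalization, and complex restrictions}\label{sec:roles}

\subsection{The comparison with the polydisc is sharp}\label{sec:sharp}

Let $G$ be any form of degree $d$ on $\C^k$, and let $\overline G$ be the form with conjugate coefficients. Consider $f(x,y)=(G(x+\mathrm{i}y),\overline G(x-\mathrm{i}y))$ on $\R^{2k}$, so that $|f|=\sqrt2\,|G(x+\mathrm{i}y)|$. Substituting $x=\frac{\zeta+\zeta'}2$ and $y=\frac{\zeta-\zeta'}{2\mathrm{i}}$ shows that $g=(G(\zeta),\overline G(\zeta'))$ is a restriction of $f$. By \eqref{eq:doubling}, $\sqrt{\Lambda_g(\eps)}$ is comparable to $\Lambda_G(\eps)$. If $X$ is uniform on $2\D^k$, then $X$ is isotropic and $\P(|f(X)|\le\eps)$ is also comparable to $\Lambda_G(\eps)$. So Theorem \ref{thm:main} is sharp up to the logarithm, for every $G$ and every $\eps$.

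Some logarithm is necessary. For $f=g=x_1x_2$ and Gaussian $X$, the probability has order $\eps\log(1/\eps)$, while $\sqrt{\Lambda_g(\eps)}$ has order $\eps\sqrt{\log(1/\eps)}$. The same example shows that Theorem \ref{thm:density} fails for nonsingular forms with $k=d=2$.

\subsection{The $\ell^2$ norm of the coefficients is not the right scale}\label{sec:norm}

Taking $k=1$ in Theorem \ref{thm:main} and using Chebyshev's inequality gives
\[
\Var f(X)\ge c_d\max_{|v|=1}|f^{\tp}(v)|^2
\]
for every isotropic log-concave $X$. Neither here nor in Corollary \ref{cor:lct}(2) can one normalize by the $\ell^2$ norm of the coefficients. To see this, we rotate an example from \cite[\S5.1]{GM26}. Let $X',X''$ be independent and uniform on the isotropic Euclidean ball in $\R^n$, and put $(x,y)=\frac1{\sqrt2}(X'+X'',X'-X'')$. This vector is isotropic and log-concave. The multi-affine polynomial $\sum x_iy_i=\frac12(|X'|^2-|X''|^2)$ has $n$ coefficients equal to $1$, but its variance is $\frac{2n}{n+4}<2$.

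\subsection{Complex restrictions cannot be avoided}\label{sec:complex}

Let $X=(t,y,z)$ be uniform on
\[
\big\{(t,y,z)\in\R\times\R^n\times\R^n:\ |y|\le\sqrt n+t,\ |z|\le\sqrt n-t\big\}.
\]
The density of $t$ is proportional to $(1-t^2/n)^n$. The covariance matrix is diagonal with entries $\Theta(1)$, so $X$ is isotropic after a harmless rescaling of the coordinates. The function $p=(\sqrt n+t)^2-|y|^2$ is nonnegative on the body, and $\E p(X)=O(1)$. Hence there is a continuous $0\le\phi\le1$, supported in $\{|p|\le n^{1/4},\ |t|\le\sqrt n/2\}$, with $\E\phi(X)\to1$. This support meets every line parallel to $e_1$ in a set of length $O(n^{-1/4})$.

Now take $k=1$ and $\cZ=\{v:\ v_1=1,\ \sum_{i>1}v_i^2=0\}$, whose only real point is $e_1$. If $W$ in Theorem \ref{thm:loc} could be chosen real, we would have $UW=e_1$. Integrating along lines parallel to $W$ and using \eqref{eq:rho} would then give $\E\phi(a+UY)=O(n^{-1/4})$, a contradiction. So complex matrices are needed even when $\cZ$ is defined over $\R$ and has a real point in the unit ball.

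\appendix

\section{Proof of Proposition \ref{prop:third}}\label{app}

The statement is invariant under translations and under the change of variables $x\mapsto B^{1/2}x$. We may therefore assume that $d\nu=e^{-\Psi}1_K\,dx$ is centered and that $\nabla^2\Psi\succeq B=I$. In particular $0\prec A\preceq I$.

We begin with the Stein kernel given by the moment map. Its construction and the bound $\tau\preceq I$ are known \cite{Kla14,Fat19}; we include the argument for the latter, since the same computation gives the second-moment bound we need.

\begin{lem}\label{lem:tau}
There is a bounded field $\tau$ of symmetric matrices on the interior of $K$ such that $\int x\,w\,d\nu=\int\tau\nabla w\,d\nu$ for all $w\in C^1(K)$, and
\[
\int\tau^2\,d\nu\preceq\tfrac12(A+A^2).
\]
\end{lem}

\begin{proof}
By \cite{BB13,CK15} and \cite[Theorem 1.1]{Kla14}, there is a smooth convex $\varphi:\R^n\to\R$ such that $\nabla\varphi$ is a diffeomorphism onto the interior of $K$, it pushes the probability measure $d\pi=e^{-\varphi}dx$ to $\nu$, and $H=\nabla^2\varphi\succ0$ is bounded. Put $\tau=H\circ(\nabla\varphi)^{-1}$. Integration by parts against $e^{-\varphi}$ gives the first identity. In particular $\int H\,d\pi=A$.

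The operator $\mathcal Lw=\tr(H^{-1}\nabla^2w)-\langle\nabla\Psi(\nabla\varphi),\nabla w\rangle$ satisfies
\[
\int w_1\,\mathcal Lw_2\,d\pi=-\int\langle H^{-1}\nabla w_1,\nabla w_2\rangle\,d\pi
\]
when one of the two functions has compact support. Fix a real unit vector $\xi$, and let $h=H[\xi]$ and $H_\xi=\partial_\xi H$. Differentiating $\log\det H=\Psi(\nabla\varphi)-\varphi$ twice in the direction $\xi$ gives
\begin{equation}\label{eq:Lh}
\mathcal Lh+h=\nabla^2\Psi(\nabla\varphi)[H\xi]+\tr(H^{-1}H_\xi H^{-1}H_\xi)\ge|H\xi|^2+\tr(H^{-1}H_\xi H^{-1}H_\xi).
\end{equation}

We claim that $\int\mathcal Lw\,d\pi\le0$ whenever $w$ is a bounded $C^2$ function and $\mathcal Lw$ is bounded below. Indeed, $\mathcal L\varphi=n-\langle\nabla\Psi(\nabla\varphi),\nabla\varphi\rangle$ is bounded. Hence, as $L\to\infty$,
\[
\int_{\{\varphi<L\}}H^{-1}[\nabla\varphi]\,d\pi=\int(L-\varphi)_+\,\mathcal L\varphi\,d\pi=O(L).
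\]
Let $\chi_L=\chi(\varphi/L)$, where $\chi:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,\frac12]$ and vanishes on $[1,\infty)$. The last display gives $\int|\mathcal L\chi_L|\,d\pi=O(1/L)$. So $\int\chi_L\,\mathcal Lw\,d\pi=\int w\,\mathcal L\chi_L\,d\pi\to0$, and the claim follows from Fatou's lemma.

First apply the claim to $w=(h-1)_+^3$. Since $|H\xi|^2\ge h^2$, \eqref{eq:Lh} gives $\mathcal Lw\ge3(h-1)_+^2(h^2-h)\ge0$. Hence $h\le1$ everywhere. As $\xi$ was arbitrary, $H\preceq I$. Consequently
\[
\tr(H^{-1}H_\xi H^{-1}H_\xi)\ge\tr(H_\xi H^{-1}H_\xi)=\sum_jH^{-1}\big[\nabla(H\xi)_j\big].
\]
By the Brascamp--Lieb inequality for $\pi$, the integral of the right-hand side is at least
\[
\sum_j\Var_\pi\big((H\xi)_j\big)=\int|H\xi|^2d\pi-|A\xi|^2.
\]
Now apply the claim to $w=h$. Integrating \eqref{eq:Lh} gives $A[\xi]\ge2\int|H\xi|^2d\pi-|A\xi|^2$, as required.
\end{proof}

In the next lemma it is important that $N$ need not be symmetric.

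\begin{lem}\label{lem:var}
Let $S=\frac12(3A+A^2)$. For every $\eta\in\R^n$ and $N\in\R^{n\times n}$,
\[
\Var_\nu\big(\langle\eta,x\rangle+\langle Nx,x\rangle\big)\le|\eta|^2+\tr(NSN^T).
\]
\end{lem}

\begin{proof}
Call the function $p$. Let $G=(N^TN+\eps I)^{-1}$ with $\eps>0$, so that $NG^{1/2}$ has operator norm at most $1$. Let $w$ solve
\[
-\tr(G\nabla^2w)+\langle G\nabla\Psi,\nabla w\rangle=p-\int p\,d\nu\quad\text{in }K,
\]
with $G\nabla w$ tangent to $\partial K$. This is a Neumann problem in the coordinates $G^{-1/2}x$, and $w$ is smooth up to the boundary. Put $u=G\nabla w$ and $M=G^{1/2}(\nabla^2w)G^{1/2}$. Integration by parts gives the equality below. The inequality follows from the Bochner--Reilly formula, the convexity of $K$, and $\nabla^2\Psi\succeq I$:
\[
\Var_\nu(p)=\int\langle\nabla p,u\rangle\,d\nu,\qquad\Var_\nu(p)\ge\int\big(\|M\|^2+|u|^2\big)\,d\nu.
\]
Subtract the inequality from twice the equality. Since $\nabla p=\eta+Nx+N^Tx$, we get
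\[
\Var_\nu(p)\le\int\big(2\langle\eta+Nx,u\rangle-|u|^2\big)\,d\nu+\int\big(2\langle x,Nu\rangle-\|M\|^2\big)\,d\nu.
\]
The first integral is at most $\int|\eta+Nx|^2d\nu=|\eta|^2+\tr(NAN^T)$. For the second, Lemma \ref{lem:tau} gives
\[
\int\langle x,Nu\rangle\,d\nu=\int\tr\big(NG^{1/2}MG^{-1/2}\tau\big)\,d\nu\le\int\|M\|\,\|G^{-1/2}\tau\|\,d\nu.
\]
So the second integral is at most $\int\tr(G^{-1}\tau^2)\,d\nu\le\frac12\tr\big(G^{-1}(A+A^2)\big)$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:third}]
Both sides of the two inequalities are additive over the real and imaginary parts of $\xi$, and the left-hand sides are increasing in $\Gamma$. So we may assume that $\xi$ is real and $\Gamma=I$.

Write $T=T(\xi)$, and let $p$ be as in Lemma \ref{lem:var}, with $\eta=A\xi$ and $N=TS^{-1}$. Then
\[
\mathrm{Cov}_\nu\big(\langle\xi,x\rangle,p\big)=|A\xi|^2+S^{-1}[T],\qquad\Var_\nu(p)\le|A\xi|^2+S^{-1}[T].
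\]
Twice the covariance is at most $A[\xi]+\Var_\nu(p)$. Therefore
\[
S^{-1}[T]\le A[\xi]-|A\xi|^2=J[A\xi].
\]
For $0<a\le1$ we have $\frac1a-1\le\frac32\cdot\frac{2}{3a+a^2}$ and $1\le2\cdot\frac2{3a+a^2}$. Hence $J\preceq\frac32S^{-1}$ and $I\preceq2S^{-1}$, and both inequalities follow.
\end{proof}

\end{document}
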